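\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}

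\begin{document}

\title{Serre positivity by one blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The positivity of Serre's intersection multiplicity was recently established by OpenAI, and Ma and Lau have given further proofs. We give a simpler proof by adding one step to Gabber's proof of nonnegativity: we blow up the ambient space along the closed fibre of the alteration. This splits off the product of the two Hilbert--Samuel multiplicities, and Gabber's argument shows that the remainder is nonnegative. In particular, that product is a lower bound for the intersection multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

We give a short proof of the theorem below. For prime ideals, the strict positivity it asserts is \cite[Theorem 1.1]{Ma}, the last case of Serre's positivity conjecture. Throughout, $p$ is a prime number and $e(-)$ is the Hilbert--Samuel multiplicity with respect to the maximal ideal.

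\begin{theorem}\label{thm:main}
Let $(S,\m)$ be an $n$-dimensional regular local ring of mixed characteristic $(0,p)$ which is ramified, that is, $p\in\m^2$. Suppose $P$ and $Q$ are ideals with $P+Q$ primary to $\m$ and $\dim(S/P)+\dim(S/Q)=n$. Then
\[
\chi(S/P,S/Q)\ \geq\ e(S/P)\,e(S/Q)\ >\ 0.
\]
\end{theorem}

Here is the background. For nonzero finitely generated modules $M$ and $N$ over a regular local ring $S$ with $\ell(M\otimes_SN)<\infty$, Serre \cite{Serre} defined
\[
\chi(M,N)=\sum_i(-1)^i\ell\big(\Tor_i^S(M,N)\big)
\]
and showed that $\dim M+\dim N\leq\dim S$. He conjectured the following statements, and proved them when $S$ contains a field or is unramified:
\begin{itemize}
\item (vanishing) if $\dim M+\dim N<\dim S$, then $\chi(M,N)=0$;
\item (positivity) if $\dim M+\dim N=\dim S$, then $\chi(M,N)>0$.
\end{itemize}
Vanishing in general is due to Roberts \cite{Roberts} and Gillet--Soul\'e \cite{GS}. Using de Jong's alterations, Gabber showed that $\chi(M,N)$ is never negative; see \cite{Berthelot,Hochster}.

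Positivity was first proved by OpenAI \cite{OpenAI}, with perfectoid rings and descent in $K$-theory. Ma \cite{Ma} shortened that proof by a reduction to the diagonal. Lau \cite{Lau} then found a proof within Gabber's framework. He shows that $\chi>0$ when the sum of the two tangent cones is dense in the tangent space, and he achieves this density on a finite cover of $S$ with an action of a symmetric group. Our proof has the same starting point as Lau's, but it needs neither a criterion for positivity nor a cover.

The bound $\chi(M,N)\geq e(M)e(N)$ in complementary dimensions is due to Serre in equal characteristic. Skalit \cite{Skalit} proved it for unramified rings, where it was also known to Gabber, and conjectured it in general. We have not found it in the literature for ramified rings.

\subsection*{Outline of the proof}
Following Gabber, we replace $\Spec(S/P)$ by a regular alteration $Z$, of degree $\delta$ say, and embed $Z$ in $X=\PP^m_S$. We choose $Z$ so that its closed fibre $A$ is a Cartier divisor. The ideal $\cL=\m\cO_Z$ of $A$ is then a globally generated line bundle. Gabber's proof of nonnegativity rests on two facts. The normal bundle $\cN$ of $Z$ is globally generated on $A$ (Lemma \ref{lem:generated}), and a subscheme with such a normal bundle has nonnegative intersection numbers (Lemma \ref{lem:nonneg}).

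Before using the second fact, we blow up $X$ along $A$. This does not change $Z$, and it has two effects. The intersection number of $Z$ with $\PP^m_{S/Q}$ drops by $\delta\,e(S/P)\,e(S/Q)$, as one sees by multiplying two Hilbert series. The normal bundle of $Z$ becomes $\cN\otimes\cL$, which is still globally generated on $A$. So the intersection number that remains is nonnegative, and the theorem follows.

This argument is carried out in Section \ref{sec:first}. Section \ref{sec:end} contains the reduction to a regular $Z$.

\subsection*{Attribution and AI disclosure}
The use of alterations and Lemmas \ref{lem:nonneg} and \ref{lem:generated} are Gabber's; we include the proofs for completeness. Lemma \ref{lem:blowup}(a) is the usual deformation to the normal cone, and Lemma \ref{lem:blowup}(b) is a form of the residual intersection formula \cite[\S9.2]{Fulton}. Alterations with Cartier closed fibre occur in \cite{KR} and \cite[\S5]{Lau}, and the latter also identifies the normal cone that appears in \eqref{eq:gr}. Lemma \ref{lem:descent} is a variant of a standard reduction \cite{Berthelot,Hochster,Dutta00}.

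It is classical that blowing up the closed point of $\Spec S$ lowers $\chi(S/P,S/Q)$ by $e(S/P)e(S/Q)$; see \cite{Tennison} and \cite[Example 20.4.3]{Fulton}. Dutta \cite{Dutta13} conjectured that the remainder is nonnegative. Gabber's argument does not apply directly on that blow-up, whose exceptional divisor has negative normal bundle. What we add is the choice of $A\subseteq X$ as the centre, which keeps the normal bundle of $Z$ globally generated.

This paper, including its proofs, was produced by an AI model (Claude).

\section{The lower bound: regular projective schemes}\label{sec:first}

The goal of this section is Theorem \ref{thm:regular}, the analogue of Theorem \ref{thm:main} with a regular projective $S$-scheme in place of $\Spec(S/P)$. The following notation will be used for the ambient space both before and after the blow-up.

\begin{setting}\label{set:first}
Let $(S,\m,k)$ be a Noetherian local ring and $X$ a projective $S$-scheme. Let $Z\subseteq X$ be a regularly embedded closed subscheme of codimension $r$, with ideal $\cI$ and normal bundle $\cN$. Let $A\subseteq Z$ be the closed fibre, defined by $\m\cO_Z$. Let $\cG$ be a coherent sheaf on $X$ with $Z\cap\Supp\cG\subseteq A$.
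\end{setting}

Suppose a complex $K$ on $X$ has finitely many nonzero homology sheaves, all coherent and supported on $A$. We put
\[
\chi(K)=\sum_{a,i}(-1)^{a+i}\ell\big(H^i(X,\mathcal H_a(K))\big).
\]
This is the Euler characteristic of $\RG(X,K)$, and it is additive on exact triangles.

Given an ideal $\cJ\subseteq\cO_X$, we use the extended Rees module
\[
\cR(\cG)=\bigoplus_{j\in\mathbb Z}\cJ^j\cG\,t^{-j}\subseteq\cG[t,t^{-1}],
\]
where $\cJ^j=\cO_X$ for $j\leq0$ and $\deg t=-1$. Its quotient by $t$ is the associated graded module $\gr\cG$. Its part in nonnegative degrees defines the strict transform $\widetilde\cG$ on the blow-up $\widetilde X$ of $X$ along $\cJ$. We write $[-]_j$ for the part of degree $j$. The long exact homology sequence gives the following fact about a complex $K$ of $\mathbb Z[t]$-modules.
\begin{itemize}
\item[$(*)$] If the cone of $t\colon K\to K$ has no homology in positive degrees, then the map $H_a(K)\to H_a(K)[1/t]$ is injective for every $a\geq0$.
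\end{itemize}

\begin{lemma}\label{lem:blowup}
In Setting \ref{set:first}, let $\cJ\supseteq\cI$ be an ideal such that $\cL=\cJ\cO_Z$ is zero or invertible. Put
\[
b_j=\chi\big([\gr\cO_Z\Lotimes_{\gr\cO_X}\gr\cG]_j\big).
\]
\begin{enumerate}
\item[(a)] If $\cJ=\cI$, then $\chi(\cO_Z\Lotimes_{\cO_X}\cG)=\sum_{j\geq0}b_j$, and this sum is finite.
\item[(b)] If $\cL$ is invertible, then $Z$ is regularly embedded in $\widetilde X$ with normal bundle $\cN\otimes\cL$, and for $j\gg0$ we have
\[
\chi(\cO_Z\Lotimes_{\cO_X}\cG)=b_0+\dots+b_{j-1}+\chi\big(\cO_Z\Lotimes_{\cO_{\widetilde X}}\widetilde\cG(j)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Locally, $\cI$ is generated by a regular sequence $w_1,\dots,w_r$, and $\cJ$ is either $\cI$ or $\cI+(z)$ with $z$ a nonzerodivisor on $\cO_Z$. So $\gr\cO_X$ is locally a polynomial ring over $\cO_X/\cJ$, with the classes of the $w_i$ among the variables. Thus $(*)$ applies to the Koszul complex on the degree one elements $w_1/t,\dots,w_r/t$ of $\cR(\cO_X)$. After inverting $t$, this complex resolves $\cO_Z[t,t^{-1}]$. Hence it is itself a resolution of the image of $\cR(\cO_X)$ in $\cO_Z[t,t^{-1}]$, which is $\cR(\cO_Z)$.

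It follows that
\[
K=\cR(\cO_Z)\Lotimes_{\cR(\cO_X)}\cR(\cG)
\]
is locally $\Kos(w_1/t,\dots,w_r/t;\cR(\cG))$. Its homology sheaves are finitely generated graded $\cR(\cO_Z)$-modules, with coherent graded pieces supported on $Z\cap\Supp\cG$. The complex $[K]_0$ is locally $\Kos(w_1,\dots,w_r;\cG)$, so inverting $t$ identifies it with $\cO_Z\Lotimes_{\cO_X}\cG$. Since $t$ is a nonzerodivisor on all three Rees modules, the cone of $t\colon[K]_{j+1}\to[K]_j$ is the complex that defines $b_j$. Therefore
\[
\chi(\cO_Z\Lotimes_{\cO_X}\cG)=b_0+\dots+b_{j-1}+\chi([K]_j)\qquad\text{for all }j\geq0.
\]

In case (a), the ring $\cR(\cO_Z)=\cO_Z[t]$ is zero in positive degrees. So $[K]_j$ is exact for $j\gg0$, and the formula follows.

In case (b), the strict transform of $Z$ is $\Proj\bigoplus_{j\geq0}\cL^j=Z$, and $\cO_{\widetilde X}(1)$ restricts to $\cL$ on it. By the first paragraph, $Z$ is regularly embedded in $\widetilde X$ with codimension $r$, and its ideal is a quotient of $\cI\otimes\cO_{\widetilde X}(-1)$. Its conormal bundle is thus a quotient of $\cN^\vee\otimes\cL^{-1}$, and the two are equal because both have rank $r$. Finally, passing to sheaves on $\Proj$ commutes with $\Tor$, and a finitely generated graded module over $\bigoplus_{j\geq0}\cL^j$ agrees in each large degree $j$ with the $j$th twist of its sheaf. So for $j\gg0$ the complexes $[K]_j$ and $\cO_Z\Lotimes_{\cO_{\widetilde X}}\widetilde\cG(j)$ have the same homology sheaves.
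\end{proof}

The next two lemmas make up Gabber's argument.

\begin{lemma}[Gabber]\label{lem:nonneg}
In Setting \ref{set:first}, suppose that $\cN|_A$ is globally generated and that $\dim\Supp\cG\leq r$. Then $\chi(\cO_Z\Lotimes_{\cO_X}\cG)\geq0$, with equality if $\dim\Supp\cG<r$.
\end{lemma}

\begin{proof}
Take $\cJ=\cI$. Then $V=\Spec\gr\cO_X$ is the total space of $\cN$, with zero section $Z$. By Lemma \ref{lem:blowup}(a), the number in question is $\chi(\cO_Z\Lotimes_{\cO_V}\gr\cG)$. We have $\dim\Supp\gr\cG\leq\dim\Supp\cG$ by \cite[Theorem 15.7]{Matsumura}. Also, $\gr\cG$ is generated by $\cG/\cI\cG$, so a power of $\m$ kills it. After filtering by powers of $\m$, it suffices to treat
\[
\chi(\cO_Z\Lotimes_{\cO_V}\cM)=\chi(\cO_A\Lotimes_{\cO_{V_A}}\cM)
\]
for a coherent sheaf $\cM$ on $V_A=V\times_ZA$ with $\dim\Supp\cM\leq\dim\Supp\cG$.

Choose a surjection of vector bundles $A\times_k\mathbb A^q_k\to V_A$. It is smooth of relative dimension $q-r$, so the pullback $\cM'$ of $\cM$ has support of dimension at most $q$. As $A$ is projective, $\RG(A\times_k\mathbb A^q_k,\cM')$ is a perfect complex over $k[T_1,\dots,T_q]$. Its derived fibres at the origin and at the generic point therefore have the same Euler characteristic. At the origin this is $\chi(\cO_A\Lotimes_{\cO_{V_A}}\cM)$. Over the generic point $\cM'$ has finite support, so the Euler characteristic is the dimension of an $H^0$. If $\dim\Supp\cG<r$, that support is empty.
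\end{proof}

\begin{lemma}[Gabber]\label{lem:generated}
In Setting \ref{set:first}, suppose that $S$ is regular, that $k$ is algebraically closed of characteristic $p$, and that $p\in\m^2$. If $X=\PP^m_S$ and $Z$ is regular, then $\cN|_A$ is globally generated.
\end{lemma}

\begin{proof}
The Artinian ring $S/\m^2$ has characteristic $p$, so it has a coefficient field $k$. Then $X_1=\PP^m_{S/\m^2}$ is the product of $\PP^m_k$ and $\Spec(S/\m^2)$ over $k$, and
\[
\Omega:=\Omega_{X_1/k}|_A=\Omega_{\PP^m_k}|_A\oplus(\m/\m^2\otimes_k\cO_A).
\]
This is a vector bundle whose dual is globally generated. Because $\cI$ vanishes on $A$, differentiation defines an $\cO_A$-linear map $\cN^\vee|_A=\cI\otimes\cO_A\to\Omega$. Its fibre at a closed point $x\in A$ is the natural map $\cI_x/\m_x\cI_x\to\m_x/\m_x^2$, where $\m_x$ is the maximal ideal of $\cO_{X,x}$. This is injective since $X$ and $Z$ are regular. So $\cN|_A$ is a quotient of $\Omega^\vee$.
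\end{proof}

We now combine the three lemmas. For a line bundle $\cL$ on a projective $k$-scheme $A$ of dimension $d-1$, the function $j\mapsto\chi(\cL^j)$ is a polynomial of degree at most $d-1$. As usual, $(\cL^{d-1}\cdot A)$ denotes its coefficient of $j^{d-1}/(d-1)!$.

\begin{theorem}\label{thm:regular}
Let $(S,\m,k)$ be a regular local ring of dimension $n$, with $k$ algebraically closed of characteristic $p$ and $p\in\m^2$. Let $Z$ be a regular projective $S$-scheme, of dimension $d$ at each closed point, such that $\cL=\m\cO_Z$ is invertible. Let $N$ be a finitely generated $S$-module of dimension $n-d$ such that $\cO_Z\otimes_SN$ is supported on the closed fibre $A$. Then
\[
\chi(\cO_Z\Lotimes_SN)\ \geq\ (\cL^{d-1}\cdot A)\,e(N).
\]
\end{theorem}

\begin{proof}
Embed $Z$ in $X=\PP^m_S$ and put $\cG=\cO_X\otimes_SN$. We are in Setting \ref{set:first}, with $r=n+m-d=\dim\Supp\cG$ and $\cO_Z\Lotimes_{\cO_X}\cG=\cO_Z\Lotimes_SN$. Apply Lemma \ref{lem:blowup}(b) to the ideal $\cJ=\cI+\m\cO_X$ of $A$.

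The bundle $\cN|_A$ is globally generated by Lemma \ref{lem:generated}, and $\cL$ is generated by $\m$. So the normal bundle $\cN\otimes\cL$ of $Z$ in $\widetilde X$ is globally generated on $A$. The sheaf $\widetilde\cG(j)$ lives on the blow-up of $\PP^m_{S/\Ann N}$, which has dimension at most $r$ and meets $Z$ only within $A$. Hence Lemma \ref{lem:nonneg} applies on $\widetilde X$, and we obtain
\begin{equation}\label{eq:ineq}
\chi(\cO_Z\Lotimes_SN)\ \geq\ b_0+\dots+b_{j-1}\qquad\text{for }j\gg0.
\end{equation}

It remains to compute the right side. We form $\cR$ and $\gr$ of $S$ and $N$ with respect to $\m$, and claim that
\begin{equation}\label{eq:gr}
\gr\cG=\gr\cO_X\Lotimes_{\gr S}\gr N.
\end{equation}
Let $z_1,\dots,z_n$ be regular parameters of $S$ and let $x\in A$ be a closed point. The $z_i$ are linearly independent in $\m_x/\m_x^2$, so they are part of a minimal set of generators of $\cJ_x$. Since $A$ is regularly embedded in $X$, that set is a regular sequence. Thus $\gr\cO_X$ is locally a polynomial ring over $\cO_A$ with the classes of the $z_i$ among the variables, and so it is flat over $\gr S=k[z_1,\dots,z_n]$. We may therefore apply $(*)$ to $\cR(\cO_X)\Lotimes_{\cR(S)}\cR(N)$. It shows that $\cR(\cO_X)\otimes_{\cR(S)}\cR(N)$ embeds in $\cG[t,t^{-1}]$, and the image is $\cR(\cG)$. Reducing modulo $t$ gives \eqref{eq:gr}.

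By \eqref{eq:gr}, we have $b_j=\chi([\gr\cO_Z\Lotimes_{\gr S}\gr N]_j)$, where $\gr\cO_Z=\bigoplus_{j\geq0}\cL^j|_A$. Put
\[
H_A(s)=\sum_{j\geq0}\chi(\cL^j|_A)\,s^j,\qquad H_N(s)=\sum_{j\geq0}\ell(\m^jN/\m^{j+1}N)\,s^j.
\]
Take a finite graded free resolution of $\gr N$ over $\gr S$, with $\beta_{a,i}$ generators of degree $i$ in homological degree $a$. Then $\sum_{a,i}(-1)^a\beta_{a,i}s^i=(1-s)^nH_N(s)$, and so
\[
\sum_{j\geq0}b_js^j=\big((1-s)^dH_A(s)\big)\cdot\big((1-s)^{n-d}H_N(s)\big).
\]
The two factors are polynomials, with values $(\cL^{d-1}\cdot A)$ and $e(N)$ at $s=1$. Hence the right side of \eqref{eq:ineq} equals $(\cL^{d-1}\cdot A)\,e(N)$ for $j\gg0$.
\end{proof}

\section{The lower bound: end of the proof}\label{sec:end}

We now pass from Theorem \ref{thm:regular} to Theorem \ref{thm:main}. Let $k$ be an algebraically closed field of characteristic $p$, with ring of Witt vectors $W$. Besides the vanishing theorem recalled in the introduction (but see Remark \ref{rem:vanishing}), we quote two results.
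\begin{itemize}
\item (de Jong) Let $B$ be an integral scheme, projective over a local ring essentially of finite type over $W$. Then there are a regular integral scheme $Z_0$ and a projective, surjective, generically finite morphism $Z_0\to B$. This is \cite[Theorems 4.1 and 6.5]{deJong}, applied to a model of $B$ of finite type over $k$ or $W$.
\item (Popescu) The ring $W[[z_1,\dots,z_n]]$ is a filtered colimit of smooth $W$-algebras. This is the theorem of \cite{Popescu} for the regular homomorphism $W\to W[[z_1,\dots,z_n]]$.
\end{itemize}

\begin{setting}\label{set:second}
Let $(S_0,\m_0)$ be a regular local ring, essentially of finite type over $W$, with residue field $W/pW=k$ and with $p\in\m_0^2$. A hat denotes $\m_0$-adic completion.
\end{setting}

We first treat the case where one of the two modules is defined over $S_0$.

\begin{theorem}\label{thm:algebraic}
In Setting \ref{set:second}, let $M$ be a finitely generated $S_0$-module of dimension $d\geq1$. Let $N$ be a finitely generated $\widehat S_0$-module of dimension $\dim S_0-d$ such that $\widehat M\otimes_{\widehat S_0}N$ has finite length. Then $\chi(\widehat M,N)\geq e(M)e(N)$.
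\end{theorem}

\begin{proof}
By a prime filtration, additivity and vanishing, we may assume that $M=R$ is a $d$-dimensional domain quotient of $S_0$. Let $B$ be the blow-up of $\Spec R$ at its closed point, and let $E=\Proj\gr R$ be the exceptional divisor. Choose $\pi\colon Z_0\to B$ by de Jong's theorem, and let $\delta$ be its degree. By the dimension formula, $Z_0$ has dimension $d$ at each closed point.

Put $Z=Z_0\times_{S_0}\widehat S_0$. The schemes $Z$ and $Z_0$ have the same closed fibre $A$, which contains all their closed points, and they have the same completed local rings at these points. So $Z$ is regular, of dimension $d$ at each closed point. The ideal $\cL=\m_0\cO_Z$ is the pullback of $\cO_B(1)$, hence invertible. Thus Theorem \ref{thm:regular} applies to $Z$ and $N$ over $\widehat S_0$.

The finitely generated $R$-module $H^i(Z_0,\cO_{Z_0})$ has rank $\delta$ for $i=0$ and rank $0$ for $i>0$. By flat base change, additivity and vanishing,
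\begin{equation}\label{eq:degree}
\chi(\cO_Z\Lotimes_{\widehat S_0}N)=\sum_i(-1)^i\chi\big(H^i(Z_0,\cO_{Z_0})\otimes_{S_0}\widehat S_0,\,N\big)=\delta\,\chi(\widehat R,N).
\end{equation}
On the other hand, $A=\pi^*E$ as Cartier divisors, so $\pi_*[A]=\delta[E]$. The projection formula \cite[Proposition 2.3 and \S20.1]{Fulton} gives
\[
(\cL^{d-1}\cdot A)=\delta\,(\cO_E(1)^{d-1}\cdot E)=\delta\,e(R).
\]
Theorem \ref{thm:regular} now reads $\delta\,\chi(\widehat R,N)\geq\delta\,e(R)\,e(N)$.
\end{proof}

\begin{remark}\label{rem:vanishing}
The vanishing used above also follows from Gabber's two lemmas, so it need not be quoted. We used only that $\chi(\widehat M,N)=0$ for $S_0$-modules $M$ with $\dim M+\dim N<\dim S_0$. By induction on $\dim M$, we may take $M=R$ to be a domain. Apply de Jong's theorem to $\Spec R$ itself and form $Z$ as above. Then \eqref{eq:degree} holds by induction, and its left side is zero by Lemmas \ref{lem:nonneg} and \ref{lem:generated}, applied to an embedding $Z\subseteq\PP^m_{\widehat S_0}$.
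\end{remark}

The last lemma shows that one of the two modules can always be defined over such a ring $S_0$, at the cost of raising the dimension.

\begin{lemma}\label{lem:descent}
Let $(S,\m,k)$ be a complete ramified regular local ring of mixed characteristic $(0,p)$, with $k$ algebraically closed, and let $P\subseteq\m$ be an ideal. There are a ring $S_0$ as in Setting \ref{set:second}, a quotient ring $R$ of $S_0$, and a surjection $\widehat S_0\to S$ such that
\[
\widehat R\Lotimes_{\widehat S_0}S=S/P,\qquad \dim R-\dim(S/P)=\dim S_0-\dim S,\qquad e(R)=e(S/P).
\]
\end{lemma}

\begin{proof}
By Cohen's theorem, $S=T/(p-f)$ with $T=W[[z_1,\dots,z_n]]$ and $f\in\m_T^2$. Write $T$ as a filtered colimit of smooth $W$-algebras, and localize each at the preimage of $\m_T$. This gives regular local rings $(T_\lambda,\m_\lambda)$ with residue field $k$ and $p\notin\m_\lambda^2$. For large $\lambda$, the element $f$ comes from compatible elements $f_\lambda\in\m_\lambda^2$. So $S$ is the filtered colimit, along local maps, of the rings $T_\lambda/(p-f_\lambda)$, and these are as in Setting \ref{set:second}.

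Put $d=\dim(S/P)$. Choose a finite free resolution $F$ of $S/P$ with $F_0=S$. Choose also $x_1,\dots,x_d\in\m$ generating a reduction of the maximal ideal of $S/P$ \cite[Theorem 14.14]{Matsumura}, and for each $z_i$ an equation of integral dependence over $(x_1,\dots,x_d)$ modulo $P$. These data involve finitely many elements and identities, so they all descend to one ring $S_0$ of the system. Let $F'$ be the descended complex and put $R=H_0(F')$.

The map $\widehat S_0\to S$ is surjective, since the residue fields agree and the $z_i$ are in the image. As both rings are regular, its kernel is generated by a regular sequence $y_1,\dots,y_c$, where $c=\dim S_0-\dim S$. The complex $\Kos(y_1,\dots,y_c;\widehat{F'})$ is quasi-isomorphic to $F$, so it has no homology in positive degrees. Remove the $y_i$ one at a time, using the long exact sequence and Nakayama's lemma. We find that $\widehat{F'}$ resolves $\widehat R$ and that $y_1,\dots,y_c$ is a regular sequence on $\widehat R$, with quotient $S/P$. This proves the first two assertions.

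The maximal ideal of $\widehat R$ is generated by the $z_i$ and the $y_i$. By the descended equations, it is integral over $(x_1,\dots,x_d,y_1,\dots,y_c)$. So \cite[Theorems 14.11 and 14.13]{Matsumura} give
\[
e(R)=e(x_1,\dots,x_d,y_1,\dots,y_c;\widehat R)=e(x_1,\dots,x_d;S/P)=e(S/P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There is a flat local extension of $S$ that is complete, has algebraically closed residue field, and has maximal ideal generated by $\m$. It is again regular and ramified, and passing to it preserves lengths, dimensions and multiplicities. So we may assume that $S$ satisfies the hypotheses of Lemma \ref{lem:descent}. Since $n\geq1$, we may also assume by symmetry that $\dim(S/P)\geq1$.

Take $S_0$ and $R$ from Lemma \ref{lem:descent}, and regard $S/Q$ as an $\widehat S_0$-module. Then
\[
\widehat R\Lotimes_{\widehat S_0}S/Q=S/P\Lotimes_SS/Q\qquad\text{and}\qquad\dim R+\dim(S/Q)=\dim S_0.
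\]
By Theorem \ref{thm:algebraic},
\[
\chi(S/P,S/Q)=\chi(\widehat R,S/Q)\geq e(R)\,e(S/Q)=e(S/P)\,e(S/Q)>0.\qedhere
\]
\end{proof}

\begin{thebibliography}{OAI26}

\bibitem[Ber97]{Berthelot}
P.~Berthelot, \emph{Alt\'erations de vari\'et\'es alg\'ebriques (d'apr\`es A.~J.~de Jong)}, S\'eminaire Bourbaki, Exp.~815, Ast\'erisque \textbf{241} (1997), 273--311.

\bibitem[dJ96]{deJong}
A.~J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

\bibitem[Dut00]{Dutta00}
S.~P. Dutta, \emph{A theorem on smoothness---Bass--Quillen, Chow groups and intersection multiplicity of Serre}, Trans. Amer. Math. Soc. \textbf{352} (2000), 1635--1645.

\bibitem[Dut13]{Dutta13}
S.~P. Dutta, \emph{Intersection multiplicity on blow-ups}, J. Algebraic Geom. \textbf{22} (2013), 85--103.

\bibitem[Ful98]{Fulton}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

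\bibitem[GS87]{GS}
H.~Gillet and C.~Soul\'e, \emph{Intersection theory using Adams operations}, Invent. Math. \textbf{90} (1987), 243--277.

\bibitem[Hoc97]{Hochster}
M.~Hochster, \emph{Nonnegativity of intersection multiplicities in ramified regular local rings following Gabber/de Jong/Berthelot}, notes, 1997.

\bibitem[KR00]{KR}
K.~Kurano and P.~Roberts, \emph{The positivity of intersection multiplicities and symbolic powers of prime ideals}, Compositio Math. \textbf{122} (2000), 165--182.

\bibitem[Lau26]{Lau}
E.~Lau, \emph{A classical proof of positivity of Serre's intersection numbers}, arXiv:2611.35847.

\bibitem[Ma26]{Ma}
L.~Ma, \emph{A short proof of Serre positivity}, arXiv:2611.31796.

\bibitem[Mat86]{Matsumura}
H.~Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[OAI26]{OpenAI}
OpenAI, \emph{Positivity of Serre's intersection multiplicity}, preprint, 2026.

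\bibitem[Pop86]{Popescu}
D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem[Rob85]{Roberts}
P.~Roberts, \emph{The vanishing of intersection multiplicities of perfect complexes}, Bull. Amer. Math. Soc. \textbf{13} (1985), 127--130.

\bibitem[Ser65]{Serre}
J.-P. Serre, \emph{Alg\`ebre locale. Multiplicit\'es}, Lecture Notes in Math. \textbf{11}, Springer, 1965.

\bibitem[Ska14]{Skalit}
C.~Skalit, \emph{Intersection multiplicity of Serre in the unramified case}, arXiv:1409.3616.

\bibitem[Ten79]{Tennison}
B.~R. Tennison, \emph{Intersection multiplicities and tangent cones}, Math. Proc. Cambridge Philos. Soc. \textbf{85} (1979), 33--42.

\end{thebibliography}

\end{document}
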